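\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title[Exponential sums on ${\bf A}^n$ and Weyl sums]{Exponential sums on ${\bf A}^n$ and Montgomery's conjecture for Weyl sums over ${\bf F}_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We bound the weights of an exponential sum on ${\bf A}^n$ in terms of the degrees of the syzygies among the partial derivatives of its leading form. This refines Katz's estimate for singular exponential sums. We deduce Montgomery's conjecture for Weyl sums of degree $k$ over ${\bf F}_q[T]$, with arbitrary lower order terms, when the characteristic exceeds $k-1$ times the dimension of the range of summation. In large fixed characteristic we obtain Weyl's inequality with the optimal exponent $1/k$.
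\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field ${\bf F}_q$ with $q=p^a$ elements and a nontrivial character $\Psi$ of its additive group. For $f\in{\bf F}_q[x_1,\ldots,x_n]$ of degree at most $k$, put
\begin{equation}
S_i(f)=\sum_{x\in({\bf F}_{q^i})^n}\Psi({\rm Trace}_{{\bf F}_{q^i}/{\bf F}_q}f(x)),\qquad
L(f;t)=\exp\biggl(\sum_{i=1}^\infty S_i(f)\frac{t^i}{i}\biggr).
\end{equation}
Let $F$ be the homogeneous part of $f$ of degree $k$. Let $\Omega_F$ be the complex of polynomial differential forms on ${\bf A}^n$ with differential $\omega\mapsto dF\wedge\omega$, that is, the Koszul complex on the partial derivatives of $F$. We give degree $1$ to each $x_i$ and to each $dx_i$, and write $H^j(\Omega_F)_s$ for the part of $H^j(\Omega_F)$ of degree $s$.

\begin{theorem}\label{criterion}
Let $J$ and $\sigma$ be real numbers, and suppose that $H^j(\Omega_F)_s=0$ whenever $j<J$ and $s<\sigma$. Then every reciprocal zero or pole of $L(f;t)$ has absolute value at most $q^{n-\min(J/2,\,\sigma/k)}$, and
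\[ |S_1(f)|\leq 3(k+2)^n\,q^{n-\min(J/2,\,\sigma/k)}. \]
\end{theorem}

{\it Remark}. If the critical locus of $F$ has codimension $c$, then $H^j(\Omega_F)=0$ for $j<c$, so one may take $J=c$ and any $\sigma$. For $p\nmid k$ this recovers the exponent $n-c/2$ of Katz\cite{K1}, which for $c=n$ is that of Deligne\cite{D1}. Theorem~\ref{criterion} does better when the first nonzero groups $H^j(\Omega_F)$ begin in high degree. Garc\'{\i}a\cite{G}, Adolphson and Sperber\cite{AS2,AS3}, and Rojas-Le\'on\cite{R} go beyond this exponent in another way, by imposing conditions on the terms of lower degree. Here those terms are arbitrary.

The main application is to Weyl sums, whose leading forms can have very large singular loci. Let $P$ be a real polynomial of degree $k$ whose leading coefficient lies within $r^{-2}$ of a reduced fraction with denominator $r$. Montgomery\cite[Chapter~3]{M} conjectured that
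\begin{equation}\label{conj}
\sum_{1\leq x\leq X}e^{2\pi iP(x)}\ll X^{1+\epsilon}\biggl(\frac1r+\frac{r}{X^k}\biggr)^{1/k}.
\end{equation}
For $r$ near $X^{k/2}$ this asserts square-root cancellation. The classical estimates have the weaker shape $X^{1+\epsilon}(r^{-1}+X^{-1}+rX^{-k})^{\kappa}$. Weyl's method gives $\kappa=2^{1-k}$, and Vinogradov's mean value theorem\cite{BDG,W} gives $\kappa=1/(k^2-k)$.

We consider the same question over ${\bf F}_q[T]$. For $\alpha\in{\bf F}_q((1/T))$, let $|\alpha|=q^{\deg\alpha}$ and let $\res\alpha$ be the coefficient of $T^{-1}$. Let $k\geq3$, $N\geq1$, and $X=q^N$. Let $G$ be any polynomial over ${\bf F}_q$ of degree less than $k$ in the coefficients of $x=x_0+x_1T+\cdots+x_NT^N$, and put
\begin{equation}\label{weyl}
S=\sum_{x\in{\bf F}_q[T],\ |x|\leq X}\Psi\bigl(\res(\alpha x^k)+G(x)\bigr).
\end{equation}
The usual Weyl sums are those with $G(x)=\res(\alpha_{k-1}x^{k-1}+\cdots+\alpha_1x)$. In the next three statements we assume that
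\begin{equation}\label{approx}
|\alpha-r'/r|\leq|r|^{-2}\quad\text{with $r,r'\in{\bf F}_q[T]$ relatively prime and $r\neq0$.}
\end{equation}

\begin{theorem}\label{large}
If $p>(k-1)(N+1)$, then
\[ |S|\leq 3q(k+2)^{N+1}\,X\biggl(\frac1{|r|}+\frac{|r|}{X^k}\biggr)^{1/k}. \]
\end{theorem}

Since $q>N$, the factor $3q(k+2)^{N+1}$ is at most $X^\epsilon$ once $N$ is large in terms of $k$ and $\epsilon$. So this is the analogue of (\ref{conj}), for all $r$. The next result allows $N$ to grow with $q$ fixed.

\begin{theorem}\label{fixed}
If $p>k$, then
\[ |S|\leq 3q^{3/2}(k+2)^{N+1}\,X^{1+(k-1)/p}
\biggl\{\biggl(\frac1{|r|}+\frac{|r|}{X^k}\biggr)^{1/k}+X^{-k/(4k-4)}\biggr\}. \]
\end{theorem}

\begin{corollary}\label{cor}
Let $\epsilon>0$, and suppose that $p$ is sufficiently large in terms of $k$ and $\epsilon$. Then for all $N$,
\[ S\ll_{k,q}X^{1+\epsilon}\biggl(\frac1{|r|}+\frac1X+\frac{|r|}{X^k}\biggr)^{1/k}. \]
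The term $1/X$ may be omitted if $|r|\leq X^{k/4}$ or $|r|\geq X^{3k/4}$.
\end{corollary}

{\it Remark}. The exponent $1/k$ cannot be increased. If $\alpha=1/r$, where $r$ is a $k$-th power with $|r|\leq X$, and $G=0$, then $S$ is a multiple of a complete sum and equals $qX|r|^{-1/k}$. We have not been able to remove the second term in Theorem~\ref{fixed}, so in fixed characteristic the analogue of (\ref{conj}) remains unproved for the middle range of~$r$. We prove nothing about sums over ${\bf Z}$.

The idea of treating (\ref{weyl}) as a complete sum on ${\bf A}^{N+1}$ and applying Katz's theorem is due to Pugin\cite{P}. It was carried out by Sawin\cite{Sa}, who bounded the dimension of the critical locus. For large $p$ that method gives the exponent $1/(2k-2)$ in place of $1/k$. A bound on the dimension can give no more, since the codimension of the critical locus can be as small as $(\deg r)/(k-1)$.

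To apply Theorem~\ref{criterion} we need a vanishing theorem for syzygies. Let $K$ be an algebraically closed field of characteristic $p>k$. Let $V_d$ be the space of binary forms of degree $d$ over $K$, identified with the polynomials in $T$ of degree at most $d$; it is zero for $d<0$. The {\it rank\/} of a linear map $\alpha:V_{kN}\to K$ is the least $d$ for which some nonzero $u\in V_d$ satisfies $\alpha(uV_{kN-d})=0$.

\begin{theorem}\label{syz}
Let $\alpha:V_{kN}\to K$ have rank $m$, and let $F(x)=\alpha(x^k)$ for $x\in V_N$.

{\rm (a)} If $p>(k-1)(N+1)$, then $H^j(\Omega_F)_s=0$ for $j<N$ and $s<m$.

{\rm (b)} For every $p>k$, $H^j(\Omega_F)_s=0$ for
\[ j<\frac{kN}{2k-2}-1-\frac{(k-1)N}{p}\qquad\text{and}\qquad s<m\biggl(1-\frac{2k-2}{p}\biggr). \]
\end{theorem}

We prove Theorem~\ref{criterion} in section 2 and Theorem~\ref{syz} in sections 3--6. The estimates for Weyl sums are derived in section 7.

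\section{Proof of Theorem \ref{criterion}}

As in \cite{AS1,AS2}, we use the fact that $\Omega_F$ is the reduction of Dwork's complex. There the vanishing of Koszul cohomology is lifted to characteristic zero. Here vanishing in low degrees is turned into divisibility of Frobenius. (For other divisibility theorems in individual cohomological degrees, see Wan and Zhang\cite{WZ}.) We may assume that $f(0)=0$ and $\sigma\geq0$.

We recall Dwork's construction from \cite{AS1}. Fix an isomorphism $\overline{\bf Q}_p\simeq{\bf C}$ and normalize $\ord p=1$. Let $\tau$ be the Frobenius automorphism of ${\bf Q}_p(\zeta_p,\zeta_{q-1})$ over ${\bf Q}_p(\zeta_p)$. Let $\gamma\in{\bf Q}_p(\zeta_p)$ be a zero of $\sum_{i\geq0}t^{p^i}/p^i$ with $\ord\gamma=1/(p-1)$, and put $\gamma_i=\sum_{h=0}^i\gamma^{p^h}/p^h$. Then
\begin{equation}\label{gamma}
\ord(p^i\gamma_i)\geq \frac{p^{i+1}}{p-1}-1.
\end{equation}
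After multiplying $f$ by a constant, we may assume that $\Psi$ is the character attached to $\gamma$ by the Artin--Hasse series ${\rm AH}$.

Write a formal $j$-form over ${\bf Q}_p(\zeta_p,\zeta_{q-1})$ as $\omega=\sum c_{v,I}\,x^v\,dx_I/x_I$, where $|I|=j$ and $v_i\geq1$ for $i\in I$. The term indexed by $(v,I)$ has degree $|v|=v_1+\cdots+v_n$. For rational $b$ with $0<b<p/(p-1)$, put
\[ \ord_b\omega=\inf_{v,I}\bigl(\ord c_{v,I}-b|v|/k\bigr). \]
Let $\Omega^j(b)$ be the Banach space of forms for which the quantity in parentheses tends to infinity with $|v|$. Let $\hat f=\sum\hat a_vx^v$ be the Teichm\"uller lifting of $f$, and put
\[ H=\sum_{i\geq0}\gamma_i\hat f^{\tau^i}(x^{p^i}),\qquad
\Phi=\exp\bigl(H(x)-H^\tau(x^p)\bigr)=\prod_v{\rm AH}(\gamma\hat a_vx^v). \]
Let $\psi$ send $x^v\,dx_I/x_I$ to $x^{v/p}\,dx_I/x_I$ if $p$ divides $v$, and to $0$ otherwise. Then $D=d+dH\wedge$ makes $\Omega^\bullet(b)$ a complex. The operator $\beta$ given on $j$-forms by $p^{n-j}\tau^{-1}\circ\psi\circ\Phi$ commutes with $D$. Since $\ord_{b/p}\Phi\geq0$,
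\begin{equation}\label{beta}
\ord_b\beta\omega\geq n-j+\ord_{b/p}\omega.
\end{equation}
The operator $\beta^a$ is linear and completely continuous, and the trace formula reads
\begin{equation}\label{trace}
L(f;t)=\prod_{j=0}^n\det(I-t\beta^a\mid\Omega^j(b))^{(-1)^{j+1}}.
\end{equation}

Let $\lambda\neq0$, and extend scalars to a finite extension containing $\lambda$. By \cite{Se}, the generalized $\lambda$-eigenspace $\Omega_\lambda$ of $\beta^a$ is a finite-dimensional subcomplex. It is the image of a continuous projector commuting with $D$, whose kernel is the image of a high power of $\beta^a-\lambda$. Because $\beta$ maps $\Omega^j(b/p)$ into $\Omega^j(b)$, the complex $\Omega_\lambda$ does not depend on $b$.

\begin{lemma}\label{weight}
If $H^j(\Omega_\lambda)\neq0$, then $|\lambda|\leq q^{n-j/2}$.
\end{lemma}

{\it Proof}. The complex $\Omega_\lambda$ is a direct summand of $\bigcup_{b>0}\Omega^\bullet(b)$. The latter computes the rigid cohomology of ${\bf A}^n$ with coefficients in the Artin--Schreier isocrystal of $f$, with Frobenius
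\[ {\rm Fr}(\omega)=\exp\bigl(H(x^q)-H(x)\bigr)\,\omega(x^q). \]
This overconvergent $F$-isocrystal has rank one, and its Frobenius eigenvalues at closed points are roots of unity. So it is pure of weight $0$, and its sum with its dual is real. For such coefficients on a smooth variety, Kedlaya's theorem\cite[Theorem~5.3.2]{Ke} says that the eigenvalues of ${\rm Fr}$ on the finite-dimensional space $H^j_{\rm rig}$ have absolute value at least $q^{j/2}$. Since $\beta^a\circ{\rm Fr}=q^n$, the number $q^n/\lambda$ is one of them. \qed

\begin{lemma}\label{slope}
If $H^j(\Omega_F)_s=0$ for all $s<\sigma$ and $H^j(\Omega_\lambda)\neq0$, then
\[ \ord\lambda\geq a(n-j+\sigma/k). \]
\end{lemma}

{\it Proof}. Write $D=\gamma\,d\hat F\wedge{}+D'$. If $1/(p-1)<b<p/(p-1)$, the first operator raises $\ord_b$ by at least $1/(p-1)-b$, and $D'$ raises it by a strictly larger amount. This is clear for $d$ and for the terms of $\hat f$ of degree less than $k$. For the $i$-th term of $dH$, (\ref{gamma}) gives the amount $p^i(p/(p-1)-b)-1$, which increases strictly with $i$.

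Choose rational numbers $1/(p-1)<b'<b<p/(p-1)$, and put $c=(b-b')\sigma/k$. Let $\omega\in\Omega^j(b)$ be a cocycle with $\ord_b\omega\geq\nu$. We claim that $\omega$ is cohomologous to a cocycle $\omega'$ with
\begin{equation}\label{improve}
\ord_b\omega'\geq\nu,\qquad \ord_{b'}\omega'\geq\nu+c.
\end{equation}
Suppose that $\ord_{b'}\omega<\nu+c$, and consider a homogeneous component $\omega_s$ with $\ord_{b'}\omega_s=\ord_{b'}\omega$. Since $\ord_{b'}\omega_s=\ord_b\omega_s+(b-b')s/k$, we have $s<\sigma$. Let $A$ be a coefficient of $\omega_s$ of least valuation. The component of degree $s+k$ of the equation $\gamma\,d\hat F\wedge\omega=-D'\omega$ shows that the reduction of $\omega_s/A$ is a cocycle of $\Omega_F$. By hypothesis it equals $dF\wedge\eta$, with $\eta$ of degree $s-k$. Lift $\eta$ to a homogeneous form $\hat\eta$ with integral coefficients and subtract $D(A\gamma^{-1}\hat\eta)$ from $\omega$. Do this for each such $s$. By the first paragraph, applied to both $b$ and $b'$, the new cocycle still has $\ord_b\geq\nu$ and has strictly larger $\ord_{b'}$. The values of $\ord_{b'}$ are discrete, so finitely many repetitions give (\ref{improve}).

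Since $b/p<b'$, (\ref{beta}) gives $\ord_b\beta\omega'\geq\nu+n-j+c$. Iterating, $\beta^{ai}\omega$ is cohomologous to a cocycle with $\ord_b\geq\nu+ai(n-j+c)$. After a finite extension of scalars this still holds, up to a constant independent of $i$. Take $\omega\in\Omega^j_\lambda$ representing an eigenvector in $H^j(\Omega_\lambda)$, and apply the continuous projector onto $\Omega_\lambda$. As $H^j(\Omega_\lambda)$ is finite-dimensional, letting $i\to\infty$ gives $\ord\lambda\geq a(n-j+c)$. Finally let $b-b'$ tend to $1$. \qed

We can now prove the theorem. Let $\lambda$ be a reciprocal zero or pole of $L(f;t)$. By Deligne\cite{D2}, $\lambda\bar\lambda=q^w$ for an integer $w$. If $w\leq2n-J$ there is nothing to prove, so assume $w>2n-J$. By (\ref{trace}), $H^j(\Omega_\lambda)\neq0$ for some $j$. Lemma~\ref{weight} gives $j\leq2n-w<J$, and then Lemma~\ref{slope} gives
\[ \ord\lambda\geq a(w-n+\sigma/k). \]
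The same inequality holds for $\bar\lambda$, which is a reciprocal zero or pole of $L(-f;t)$. Adding the two, we get $w\geq2(w-n+\sigma/k)$, that is, $w\leq2n-2\sigma/k$. This is the first assertion. The second follows because $L(f;t)$ has at most $3(k+2)^n$ zeros and poles, counted with multiplicity\cite{K2}. \qed

\section{Koszul complexes}

In sections 3--6 we work over $K$, and we put $l=k-1$ and $n=N+1$. By a {\it complex\/} we mean a cochain complex $M$ of graded modules over a graded polynomial ring, with a differential of degree $k$. An element of $M^j$ of degree $s$ has {\it bidegree\/} $(j,s)$. For real $J$ put
\[ \sigma_J(M)=\inf\{s : H^j(M)_s\neq0\text{ for some }j<J\}, \]
where $\inf\emptyset=+\infty$.

For a homogeneous ring element $\phi$ of degree $\delta$, let $M\langle\phi\rangle=M\oplus\theta M$. Here $\theta$ is an exterior variable of bidegree $(1,k-\delta)$, and the differential is $d+\phi\theta$. There is an exact sequence
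\begin{equation}\label{les}
H^{j-1}(M)_{s-k+\delta}\to H^j(M\langle\phi\rangle)_s\to H^j(M)_s
\xrightarrow{\phi}H^j(M)_{s+\delta}\to H^{j+1}(M\langle\phi\rangle)_{s+k}.
\end{equation}
Iterating defines $M\langle\phi_1,\ldots,\phi_r\rangle$, and each $\phi_i$ annihilates the cohomology of this complex. An invertible linear change among $\phi_i$ of the same degree gives an isomorphic complex.

\begin{lemma}\label{rules}
{\rm (a)} If $\deg\phi\leq k$ and $\phi$ annihilates $H^\bullet(M)$, then $\sigma_J(M\langle\phi\rangle)=\sigma_J(M)$.

{\rm (b)} If $\phi\phi'$ annihilates $H^\bullet(M)$, then
\[ \sigma_J(M)\geq\min\{\sigma_J(M\langle\phi\rangle),\ \sigma_J(M\langle\phi'\rangle)-\deg\phi\}. \]

{\rm (c)} If $\phi$ acts surjectively on $M$, then $\sigma_J(M\langle\phi\rangle)=\sigma_J(\ker\phi)$.

{\rm (d)} If $\deg z=1$ and $z$ acts injectively on $M$, then $\sigma_J(M\langle z\rangle)=l+\sigma_{J-1}(M/zM)$. If in addition the degrees occurring in $M$ are bounded below, then $\sigma_J(M)\geq\sigma_J(M/zM)$.
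\end{lemma}

{\it Proof}. Part (a) follows from (\ref{les}). For (b), a nonzero class $\omega$ either is killed by $\phi$, and lifts to $M\langle\phi\rangle$, or gives a nonzero class $\phi\omega$ that lifts to $M\langle\phi'\rangle$. In (c) and (d), the Koszul complex is quasi-isomorphic to $\ker\phi$ and to $\theta(M/zM)$, respectively. Finally, a nonzero class of least degree in $H^j(M)$ is not divisible by $z$, so it has nonzero image in $H^j(M/zM)$. \qed

By (a), elements $\phi_i$ of degree at most $k$ that happen to be zero may be discarded without changing $\sigma_J$.

Let $R=K[x_0,\ldots,x_N]$ be the coordinate ring of $V_N$. Then
\[ \Omega_F=R\langle\partial F/\partial x_0,\ldots,\partial F/\partial x_N\rangle. \]
For a closed cone $Z\subset V_N$, let $H^j_Z(\Omega_F)$ be the hypercohomology with supports in $Z$. The differential of $\Omega_F$ preserves $s-kj$, and we grade $H^j_Z(\Omega_F)$ by the same rule. We have $H^j_Z(\Omega_F)=0$ for $j<\codim Z$.

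We shall use the telescope model for these groups. Suppose $Z$ is defined by forms $\eta_0,\ldots,\eta_L$ of degree $l$. Let $B_0,\ldots,B_L$ be variables of degree $l$, and let $E=K[B_0^{-1},\ldots,B_L^{-1}]$ be the graded dual of $K[B_0,\ldots,B_L]$. It is a module over the latter ring, with $B_c\cdot1=0$. Then
\begin{equation}\label{tel}
H^j_Z(\Omega_F)=H^j\bigl((\Omega_F\otimes_KE)\langle\eta_0-B_0,\ldots,\eta_L-B_L\rangle\bigr).
\end{equation}
Indeed, for a single form $\eta$ there is an $R$-linear quasi-isomorphism from the complex $(R\otimes K[B^{-1}])\langle\eta-B\rangle$ to the \v Cech complex $R\to R_\eta$. It sends $1$ to $1$, $B^{-i}$ to $0$ for $i>0$, and $\theta B^{-i}$ to $\eta^{-i-1}$ for $i\geq0$. All the modules are flat over $R$, so (\ref{tel}) follows by taking tensor products.

\section{Some reduction steps}

Let $\alpha$ and $F$ be as in Theorem~\ref{syz}. We may assume $\alpha\neq0$. Say that $u\in V_d$ {\it annihilates\/} $\alpha$ if $\alpha(uV_{kN-d})=0$. Call $u\neq0$ a {\it denominator\/} if it annihilates $\alpha$ and no proper divisor does. Degrees and divisibility refer to binary forms, and denominators are taken up to scalars. Counting dimensions gives
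\begin{equation}\label{mbound}
m\leq kN/2+1.
\end{equation}
If $\deg u+\deg u'\leq kN+1$, another dimension count shows that the multiples of $u$ and of $u'$ in $V_{kN}$ span the multiples of their greatest common divisor. Hence distinct denominators satisfy
\begin{equation}\label{two}
\deg u+\deg u'\geq kN+2.
\end{equation}

The critical locus $\Sigma$ of $F$ consists of the $x\in V_N$ such that $x^l$ annihilates $\alpha$. It is therefore the union, over all denominators $u$, of the linear spaces
\[ Z_u=\{x\in V_N : u\text{ divides }x^l\}. \]
If $Z_u\neq0$, then $\deg u\leq lN$ and $\codim Z_u\geq(\deg u)/l$.

Fix a denominator $u$ with $\deg u\leq kN+1$. After a change of coordinate on ${\bf P}^1$, we may assume that $u$ does not vanish at infinity, so that $u=\prod_\pi(T-\pi)^{e_\pi}$. Put
\[ L=\deg u-N-2. \]
The map $\alpha$ factors through $K[T]/(u)$, so it has the form $v\mapsto\res(Av/u)$. Since $u$ is a denominator, $A$ is a unit modulo $u$. Let $\eta=\sum\eta_cT^c$ be the remainder of $Ax^l$ on division by $u$. The $\eta_c$ are forms of degree $l$ in $R$, and
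\[ \partial F/\partial x_i=k\res(\eta T^i/u)\qquad(0\leq i\leq N). \]
These derivatives span the same space as the $\eta_c$ with $c>L$. Thus $\Sigma$ is defined by the condition $\eta\in V_L$, and $Z_u$ is cut out of $\Sigma$ by $\eta_0,\ldots,\eta_L$. (If $L<0$, this list is empty and $E=K$.)

For $B\in V_L$ put $y=A^{-1}B\in K[T]/(u)$. Let $x_{\pi,i}$ and $y_{\pi,i}$ be the coefficients of $(T-\pi)^i$ in the expansions of $x$ and $y$ at $\pi$; the latter is defined for $i<e_\pi$. Let $W$ be the collection of bilinear forms in $x$ and $B$ given by
\begin{equation}\label{W}
W_{\pi,c}=\sum_{i+i'=c}(li-i')\,x_{\pi,i}\,y_{\pi,i'}\qquad(1\leq c<e_\pi).
\end{equation}
They have degree $k$. They are Taylor coefficients of $ly\,dx/dT-x\,dy/dT$, so they vanish identically when $x^l$ is substituted for $y$. This logarithmic derivative also underlies Sawin's computation of tangent spaces\cite{Sa}, and the next lemma is a variant of his estimate.

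\begin{lemma}\label{dim}
Let $Y$ be an irreducible component of $\Sigma$ containing a nonzero point of $Z_u$. Then $\codim Y\geq(\deg u)/l-lN/p$. If $p>lN$, then $Y=Z_u$.
\end{lemma}

{\it Proof}. Let $x$ be the point, and let $i_\pi$ be its order of vanishing at $\pi$, so that $li_\pi\geq e_\pi$. Suppose that $0\neq B\in V_L$ and $W(x,B)=0$. Since $N+L<\deg u$, there is a $\pi$ at which the order $i'$ of $B$ satisfies $i_\pi+i'<e_\pi$. The equation $W_{\pi,i_\pi+i'}=0$ then gives $i'\equiv li_\pi\pmod p$.

So an element of the kernel of $W(x,\cdot)$ is determined by those $y_{\pi,i'}$ with $i'<e_\pi$ and $i'\equiv li_\pi\pmod p$. There are at most $\sum_\pi li_\pi/p\leq lN/p$ of them, so the kernel has dimension at most $lN/p$.

At every point of $\Sigma$, the vector $B=\eta$ solves the linear system $W=0$. By Cramer's rule, near $x$ the restrictions of $\eta_0,\ldots,\eta_L$ to $\Sigma$ are combinations, with regular coefficients, of at most $lN/p$ of them. Krull's theorem gives $\dim Y\leq\dim Z_u+lN/p$. If $p>lN$, these functions all vanish near $x$, so $Y=Z_u$. \qed

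Put
\[ \rho=\begin{cases}0&\text{if }p>lN,\\ \max(L,0)/l+lN/p&\text{otherwise,}\end{cases}
\qquad\quad \chi(e)=e-(l-1)\biggl\lfloor\frac{e+l-1}{p}\biggr\rfloor. \]

\begin{proposition}\label{local}
We have $H^j_{Z_u}(\Omega_F)_s=0$ for $j<n-\rho$ and $s<\sum_\pi\chi(e_\pi)$.
\end{proposition}

We first explain how the proposition implies Theorem~\ref{syz}. The cohomology of $\Omega_F$ is supported on $\Sigma$, so $H^j(\Omega_F)=H^j_\Sigma(\Omega_F)$. For closed cones $Z$ and $Y$ there is a Mayer--Vietoris sequence
\begin{equation}\label{MV}
H^j_Z(\Omega_F)\oplus H^j_Y(\Omega_F)\to H^j_{Z\cup Y}(\Omega_F)\to H^{j+1}_{Z\cap Y}(\Omega_F).
\end{equation}

Suppose $p>l(N+1)$. Part (a) is clear if $\Sigma=0$. Otherwise, by Lemma~\ref{dim}, $\Sigma$ is a finite union of nonzero spaces $Z_u$, any two of which meet only at the origin. By (\ref{MV}), the groups $H^j_{Z_u}(\Omega_F)$ generate $H^j(\Omega_F)$ for $j+1<n$. For each of these $u$ we have $\rho=0$ and $e_\pi+l-1<p$, so that $\sum\chi(e_\pi)=\deg u\geq m$. This proves (a).

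For (b) we may assume $p>2l$, since otherwise the condition on $s$ forces $s<0$. Take $u$ of degree $m$, and put $\rho'=\max(L,0)/l+lN/p$, so that $\rho'\geq\rho$. Let $Y$ be the union of the origin and the components of $\Sigma$ not contained in $Z_u$. Each such component contains a nonzero point of some $Z_{u'}$ with $u'\neq u$. By (\ref{two}) and Lemma~\ref{dim},
\[ \codim Y\geq\min\{n,\ (kN+2-m)/l-lN/p\}\geq N-\rho'. \]
By (\ref{MV}), $H^j_{Z_u}(\Omega_F)$ maps onto $H^j(\Omega_F)$ for $j<N-1-\rho'$. By (\ref{mbound}), $L\leq(k-2)N/2$, so
\[ N-1-\rho'\geq kN/(2l)-1-lN/p. \]
If $\chi(e)\neq e$, then $e\geq p-l+1>l$, so $e+l-1<2e$. Hence $\sum\chi(e_\pi)\geq m(1-2l/p)$. This proves (b).

Next we reduce Proposition~\ref{local} to two lemmas. From now on $g$, $h$, $v$ denote monic polynomials whose roots are among the roots $\pi$ of $u$. For $\deg g\leq n$, let $R_g$ be the coordinate ring of the subspace $gV_{N-\deg g}$ of $V_N$. Put
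\[ C=(R\otimes_KE)\langle W\rangle. \]
Define the {\it order\/} of a monomial in $C$ to be the number of its factors $B_c^{-1}$ plus the number of its exterior variables attached to $W$. The differential preserves the order. Hence $C=\bigoplus_{\nu\geq0}C^{(\nu)}$, where the part $C^{(\nu)}$ of order $\nu$ is a bounded complex of finitely generated free $R$-modules, in cohomological degrees $\geq0$.

\begin{lemma}\label{first}
If $u$ divides $g^l$ and $\deg g\leq n$, then $\sigma_{n-\rho-\deg g}(C\otimes_RR_g)\geq0$.
\end{lemma}

We write $\langle x^l\bmod v\rangle$ for the Koszul construction on the coordinates of $x^l$ in a basis of $K[T]/(v)$.

\begin{lemma}\label{second}
Let $J\leq n$. Let $M$ be a bounded complex of finitely generated free graded $R$-modules in cohomological degrees $\geq0$. Suppose that $\sigma_{J-\deg g}(M\otimes_RR_g)\geq0$ whenever $u$ divides $g^l$ and $\deg g\leq n$. Then
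\[ \sigma_J(M\langle x^l\bmod u\rangle)\geq\sum_\pi\chi(e_\pi). \]
\end{lemma}

{\it Proof of Proposition \ref{local}}. By (\ref{tel}) and the description of the partial derivatives above, we must bound $\sigma_{n-\rho}(\Gamma)$ from below, where
\[ \Gamma=(R\otimes_KE)\langle(x^l-y)\bmod u\rangle. \]
The forms $W$ lie in the ideal generated by the coordinates of $x^l-y$. So Lemma~\ref{rules}(a) allows us to replace $\Gamma$ by
\[ \Gamma\langle W\rangle=C\langle(x^l-y)\bmod u\rangle. \]
Give order zero to the exterior variables attached to $x^l-y$. In the corresponding part of the differential, the terms from $x^l$ preserve the order and those from $y$ lower it by one. The order therefore defines an exhaustive increasing filtration with graded pieces $C^{(\nu)}\langle x^l\bmod u\rangle$, $\nu\geq0$. By Lemma~\ref{first}, each $C^{(\nu)}$ satisfies the hypothesis of Lemma~\ref{second} with $J=n-\rho$. The proposition follows. \qed

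\section{Proof of Lemma \ref{first}}

Let $E_h\subset E$ be the graded dual of the coordinate ring of the subspace $hV_{L-\deg h}$ of $V_L$. For $g$ as in the lemma, put
\[ C_{g,h}=(R_g\otimes_KE_h)\langle W\rangle, \]
so that $C_{g,1}=C\otimes_RR_g$. Call the pair $(g,h)$ {\it terminal\/} if $\deg g=n$ or $\deg h>L$.

Suppose $(g,h)$ is not terminal. Then $\deg g+\deg h\leq N+L<\deg u$. So we can choose $\pi$ at which the orders $i$ of $g$ and $i'$ of $h$ satisfy $i+i'<e_\pi$. Note that $0<li-i'\leq lN$, since $li\geq e_\pi$. Put $t=T-\pi$. Then $x_{\pi,i}$ acts injectively on $C_{g,h}$ with cokernel $C_{tg,h}$, and $y_{\pi,i'}$ acts surjectively with kernel $C_{g,th}$. Moreover, $W_{\pi,i+i'}$ acts as
\[ (li-i')\,x_{\pi,i}\,y_{\pi,i'}. \]
If $p\nmid li-i'$, the product $x_{\pi,i}y_{\pi,i'}$ therefore annihilates the cohomology. Parts (b), (c), (d) of Lemma~\ref{rules} give, for every $J$,
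\begin{equation}\label{ordinary}
\sigma_J(C_{g,h})\geq\min\{\sigma_J(C_{g,th}),\ \sigma_{J-1}(C_{tg,h})\}.
\end{equation}
If $p\mid li-i'$, call the step {\it exceptional}. In this case we apply the last assertion of Lemma~\ref{rules}(d) to each summand of fixed order, and get
\begin{equation}\label{exceptional}
\sigma_J(C_{g,h})\geq\sigma_J(C_{tg,h}).
\end{equation}

Suppose the lemma is false. Start from the triple $(g,1,n-\rho-\deg g)$ and apply (\ref{ordinary}) or (\ref{exceptional}) repeatedly. We obtain a finite sequence of triples $(g,h,J)$, each with $\sigma_J(C_{g,h})<0$, ending in a terminal pair. The number $J+\deg g$ increases by one at an exceptional step and is otherwise unchanged.

We claim that there are at most $\rho$ exceptional steps. If $p>lN$ there are none. In general, fix $\pi$. Let $(i_1,i_1'),\ldots,(i_r,i_r')$ be the orders of $(g,h)$ at $\pi$ just before the successive exceptional steps at $\pi$, and put $(i_0,i_0')=(0,0)$. The successive differences satisfy
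\[ \Delta i\geq1,\qquad\Delta i'\geq0,\qquad l\Delta i\equiv\Delta i'\pmod p. \]
So either $\Delta i'\geq l\Delta i\geq l$, or $l\Delta i\geq p$. Hence $r\leq i_r'/l+li_r/p$. Before the last step we have $\deg h\leq L$ and $\deg g\leq N$, so summing over $\pi$ proves the claim.

The final triple thus has $J+\deg g\leq n$. If $\deg g=n$, then $J\leq0$ and $\sigma_J(C_{g,h})=+\infty$. If $\deg h>L$, then $E_h=K$ and $C_{g,h}$ has no elements of negative degree. In both cases we have a contradiction. \qed

{\it Remark}. The exceptional steps limit the range of $j$ in Theorem~\ref{syz}(b), and so produce the second term in Theorem~\ref{fixed}. They occur because in characteristic $p$ the equation $ly\,dx=x\,dy$ is also solved by $x^l$ times any $p$-th power.

\section{Proof of Lemma \ref{second}}

We begin with a statement at one point $\pi$. Let $\deg g\leq N$, and let $z=x/g$ be the general element of $V_{N-\deg g}$. Put $t=T-\pi$ and expand
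\[ z=\sum_iz_it^i,\qquad z^l=\sum_c(z^l)_c\,t^c. \]
The coefficients lie in $R_g$, and $z_0$ is a nonzero linear form. Let $Q$ be a bounded complex of finitely generated free graded $R_g$-modules, and put
\[ Q_e=Q\langle(z^l)_0,\ldots,(z^l)_{e-1}\rangle. \]

\begin{lemma}\label{step}
Let $e\geq1$.

{\rm (a)} We have $\sigma_J(Q_e)\geq\sigma_J(Q_e\langle z_0\rangle)-(l-1)$.

{\rm (b)} If $p\nmid e(e+1)\cdots(e+l-1)$, then
\[ \sigma_J(Q_e)\geq\min_{0\leq i<l}\bigl(\sigma_J(Q_{e+i}\langle z_0\rangle)-i\bigr). \]
\end{lemma}

Part (b) is modelled on the Rogers--Selberg recursion, as interpreted in \cite{CLM}. For $l=2$, the cocycles $\mu_c$ and the identity (\ref{wr}) below appear in work of Gorsky, Oblomkov, and Rasmussen\cite{GOR} on torus knots.

{\it Proof}. The element $z_0^l=(z^l)_0$ annihilates $H^\bullet(Q_e)$. So for any nonzero class $\omega$ there is $i<l$ such that $z_0^i\omega$ is nonzero and killed by $z_0$. This class lifts to $Q_e\langle z_0\rangle$, which proves (a).

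For (b), let $\Lambda$ be the exterior algebra over $R_g$ on generators $\xi_0,\xi_1,\ldots$ of bidegree $(-1,-1)$, with $d\xi_c=(z^l)_c$. Let $\Lambda_e$ be the subalgebra generated by $\xi_0,\ldots,\xi_{e-1}$. By the self-duality of the Koszul complex,
\begin{equation}\label{shift}
H^j(\Lambda_e\otimes Q)_s=H^{j+e}(Q_e)_{s+e}.
\end{equation}
Put $\xi=\sum\xi_ct^c$ and $\partial=t\,d/dt$, and define
\[ \mu=l(\partial z)\xi-z\,\partial\xi=\sum_c\mu_ct^c. \]
Then $d\mu=0$. Each $\mu_c$ has bidegree $(-1,0)$, and $\mu_c+cz_0\xi_c\in\Lambda_c$. We claim that
\begin{equation}\label{wr}
\mu\cdot\partial\mu\cdots\partial^{l-1}\mu=(-1)^l\,d(\xi\cdot\partial\xi\cdots\partial^l\xi).
\end{equation}
To see this we may invert $z_0$. Put $\zeta=\xi/z^l$, so that $d\zeta=1$ and $\mu=-z^k\partial\zeta$. Since odd elements have square zero, the left side of (\ref{wr}) is $(-1)^lz^{kl}\,\partial\zeta\cdots\partial^l\zeta$. For the same reason, $\xi\cdot\partial\xi\cdots\partial^l\xi=z^{kl}\,\zeta\cdot\partial\zeta\cdots\partial^l\zeta$. Applying $d$ gives (\ref{wr}).

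We may assume that $\sigma_J(Q_e)$ is finite. Put $s=\sigma_J(Q_e)-e$, and let $j$ be least such that $H^j(\Lambda_e\otimes Q)_s\neq0$. Then $j+e<J$, and
\begin{equation}\label{min}
H^{j'}(\Lambda_e\otimes Q)_{s'}=0\qquad\text{for }j'<j\text{ and }s'\leq s.
\end{equation}
Let $\omega\in\Lambda_e\otimes Q$ be a cocycle of bidegree $(j,s)$ that is not a coboundary. Put $\omega_0=\omega$ and
\[ \omega_i=\mu_{e+i-1}\cdots\mu_{e+1}\mu_e\,\omega\in\Lambda_{e+i}\otimes Q. \]
This is a cocycle of bidegree $(j-i,s)$. The main point is that $\omega_l$ is a coboundary in $\Lambda_{e+l}\otimes Q$.

We first show that it is a coboundary in $\Lambda\otimes Q$. Let $\nu=e+(e+1)+\cdots+(e+l-1)$. The coefficient of $t^\nu$ on the left side of (\ref{wr}) is
\[ \sum_{\substack{c_1<\cdots<c_l\\ c_1+\cdots+c_l=\nu}}\ \prod_{i<i'}(c_{i'}-c_i)\ \mu_{c_1}\cdots\mu_{c_l}. \]
The only term with $c_1\geq e$ is a multiple of $\mu_e\cdots\mu_{e+l-1}$, and its coefficient is nonzero because $p>l$. For $c<e$, (\ref{min}) shows that $\mu_c\omega=d\omega'_c$ for some $\omega'_c\in\Lambda_e\otimes Q$. Multiplying (\ref{wr}) by $\omega$, we therefore get $\omega_l=d\Theta$. Here $\Theta$ has bidegree $(j-l-1,s-k)$ and is a linear combination of elements
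\[ \mu_{c_2}\cdots\mu_{c_l}\,\omega'_{c_1}\qquad\text{and}\qquad\xi_{c_0}\xi_{c_1}\cdots\xi_{c_l}\,\omega. \]
In an element of the second kind, the indices are distinct and have sum $\nu$, so one of them is less than $e$. We can therefore write
\[ \Theta=\sum_I\xi_I\Theta_I,\qquad\Theta_I\in\Lambda_e\otimes Q, \]
a finite sum over sets $I$ of at most $l$ integers $\geq e$. The bidegree of $\Theta_I$ is $(j-l-1+|I|,\ s-k+|I|)$, which lies in the range of (\ref{min}).

Now we remove the variables $\xi_c$ with $c\geq e+l$. Among the sets $I$ that contain such an index and have $\Theta_I\neq0$, choose one of largest cardinality. The coefficient of $\xi_I$ in $d\Theta$ is then $\pm d\Theta_I$. It vanishes, because $\omega_l\in\Lambda_{e+l}\otimes Q$. By (\ref{min}), $\Theta_I=d\Xi$ with $\Xi\in\Lambda_e\otimes Q$. Subtracting $\pm d(\xi_I\Xi)$ from $\Theta$ removes the term indexed by $I$, and otherwise changes only terms indexed by proper subsets of $I$. After finitely many such operations $\Theta$ lies in $\Lambda_{e+l}\otimes Q$, as required.

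Consequently there is an $i$, $0\leq i<l$, such that $\omega_i$ is not a coboundary in $\Lambda_{e+i}\otimes Q$, while $\omega_{i+1}=\mu_{e+i}\omega_i$ is a coboundary in $\Lambda_{e+i+1}\otimes Q$. Taking the coefficient of $\xi_{e+i}$ shows that $(e+i)z_0\omega_i$ is a coboundary in $\Lambda_{e+i}\otimes Q$. Since $p\nmid e+i$, the class of $\omega_i$ is killed by $z_0$. By (\ref{shift}) and (\ref{les}), it lifts to a nonzero class of $Q_{e+i}\langle z_0\rangle$ of bidegree $(j+e,\ \sigma_J(Q_e)+i)$. This proves (b). \qed

We now prove Lemma~\ref{second}. For $g$ and $v$ such that $\deg g\leq n$ and $u$ divides $g^lv$, put
\[ M_{g,v}=(M\otimes_RR_g)\langle z^l\bmod v\rangle,\qquad z=x/g. \]
Let $e_\pi(v)$ be the order of $v$ at $\pi$. We show by descending induction on $\deg g$ that
\begin{equation}\label{ind}
\sigma_{J-\deg g}(M_{g,v})\geq\sum_\pi\chi(e_\pi(v)).
\end{equation}
The lemma is the case $g=1$, $v=u$.

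If $\deg g=n$, the left side of (\ref{ind}) is $+\infty$. If $v=1$, then (\ref{ind}) is the hypothesis, since $\chi(0)=0$. Otherwise choose $\pi$ with $e=e_\pi(v)\geq1$. By the Chinese remainder theorem $M_{g,v}=Q_e$, where $Q=(M\otimes_RR_g)\langle z^l\bmod v/t^e\rangle$.

Modulo $z_0$, the polynomial $z$ is divisible by $t$. The first $l$ coefficients of $z^l$ at $\pi$ then vanish, and the later ones are those of $(z/t)^l$. At the other roots of $v$, the factor $t$ is a unit. So by Lemma~\ref{rules}(a) and (d),
\[ \sigma_{J-\deg g}(Q_{e+i}\langle z_0\rangle)=l+\sigma_{J-\deg g-1}(M_{tg,v_i}), \]
where $v_i$ is obtained from $v$ by replacing the exponent $e$ with $\max(e+i-l,0)$. Since $u$ divides $(tg)^lv_i$, the induction hypothesis applies to $M_{tg,v_i}$.

If $p\nmid e(e+1)\cdots(e+l-1)$, then (\ref{ind}) follows from Lemma~\ref{step}(b), because
\[ l-i+\chi(\max(e+i-l,0))\geq\chi(e)\qquad(0\leq i<l). \]
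Otherwise $\lfloor(e+l-1)/p\rfloor=\lfloor(e-1)/p\rfloor+1$, so
\[ 1+\chi(\max(e-l,0))\geq\chi(e), \]
and (\ref{ind}) follows from Lemma~\ref{step}(a). This establishes Lemma~\ref{second}, and with it Theorem~\ref{syz}. \qed

\section{Proof of Theorems \ref{large} and \ref{fixed}}

Take $K=\overline{\bf F}_q$. The sum (\ref{weyl}) is $S_1(f)$, where $f=F+G$ and $F(x)=\res(\alpha x^k)$ are polynomials in $n=N+1$ variables. Koszul cohomology commutes with extension of scalars, so Theorem~\ref{syz} applies to $F$. Let $m$ be the rank of the map $v\mapsto\res(\alpha v)$ on $V_{kN}$, and put
\[ m_0=\min(\deg r,\ kN-\deg r). \]
Then $m_0\leq kN/2$ and $q^{-m_0}\leq|r|^{-1}+|r|X^{-k}$. Both theorems are trivial if $m_0\leq0$, so we assume $m_0>0$.

We claim that $m\geq m_0$. Extend $|\cdot|$ to $K((1/T))$, and let $\|\cdot\|$ denote the absolute value of the fractional part. A nonzero annihilator $u\in V_m$ satisfies $\|u\alpha\|\leq q^{-(kN-m+2)}$. Suppose $m<\deg r$. Then $\|ur'/r\|\geq|r|^{-1}$, while $|u(\alpha-r'/r)|<|r|^{-1}$ by (\ref{approx}). Hence $\|u\alpha\|\geq|r|^{-1}$, and so $m\geq kN+2-\deg r$. This proves the claim.

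If $p>l(N+1)$, Theorem~\ref{syz}(a) lets us apply Theorem~\ref{criterion} with $J=N$ and $\sigma=m_0$. Since $m_0/k\leq N/2$, we get $|S|\leq3(k+2)^nq^{n-m_0/k}$. This proves Theorem~\ref{large}.

For any $p>k$, Theorem~\ref{syz}(b) lets us take
\[ J=\frac{kN}{2l}-1-\frac{lN}{p},\qquad\sigma=m_0\biggl(1-\frac{2l}{p}\biggr). \]
(If $\sigma\leq0$, the hypothesis of Theorem~\ref{criterion} holds trivially.) We have
\[ \frac{\sigma}{k}\geq\frac{m_0}{k}-\frac{lN}{p},\qquad
\frac J2\geq\frac{kN}{4l}-\frac12-\frac{lN}{p}, \]
and Theorem~\ref{fixed} follows.

Finally, $(k+2)^NX^{l/p}\leq X^\epsilon$ as soon as $l/p+\log(k+2)/\log p\leq\epsilon$. The number $k/(4k-4)$ exceeds both $1/k$ and $1/4$. The first inequality gives the estimate of Corollary~\ref{cor}, and the second gives its last assertion. \qed

\end{document}
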